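# Finite-time blow-up for the viscous primitive equations without thermal diffusion, under smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** The viscous primitive equations are globally regular when the density diffuses, horizontally or vertically. We show that singularities can form when it does not diffuse. Starting from a statically stable fluid at rest, we construct a solution whose density is exactly transported, never overturns, and becomes discontinuous in finite time. The body force is $C^\infty$ in space and time, up to and including the singular time. The result holds for all positive viscosities and every rotation rate. Without rotation the solution is two-dimensional, and the force can be replaced by a smooth heat source.

## 1. Introduction

On $\Omega=\mathbb T^2\times(0,1)$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider

$$
\begin{aligned}
&m(\rho)\big(\partial_t\mathbf v+\mathbf v\cdot\nabla_h\mathbf v+w\,\partial_z\mathbf v+f\mathbf v^\perp\big)+\nabla_hp-\nu_h\Delta_h\mathbf v-\nu_z\partial_z^2\mathbf v=F,\\
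&\partial_zp=-g\rho,\qquad \operatorname{div}_h\mathbf v+\partial_zw=0,\\
&\partial_t\rho+\mathbf v\cdot\nabla_h\rho+w\,\partial_z\rho=Q,\\
&w=0\ \text{ and }\ \partial_z\mathbf v=0\quad\text{at }z=0,1 .
\end{aligned}\tag{PE}
$$

The standard primitive equations have $m\equiv1$. The choice $m(\rho)=\rho$ gives the equations studied by Fan, Luo, Mao and Wang [11], who use no-slip lids.

### Previous results

*With diffusion.* Cao and Titi [7] proved global regularity for large data in three dimensions, with a heat source; see also Kobelkov [14] and Kukavica–Ziane [15]. Cao and Titi [8] and Cao, Li and Titi [3–6] then reduced the dissipation needed. Horizontal viscosity suffices, together with either horizontal or vertical diffusion of the density. Wang and Ziane [19] give a recent extension.

*Without diffusion.* Local well-posedness is known [11, 17], as is global existence for small perturbations of a strictly stable stratification [11, 16]. To my knowledge, the large-data question has been open even in two dimensions, with or without a force. The non-hydrostatic analogue, the two-dimensional viscous Boussinesq system without diffusion, is globally regular [9, 12].

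*Blow-up.* Singular solutions of the primitive equations are known without viscosity [2, 13, 20]. I know of none with $\nu_h>0$.

### New results

Call $\rho_0\in C^\infty[0,1]$ a *three-layer profile* if it is nonincreasing, is constant near $0$, near $1$ and near some $z_*\in(0,1)$, and satisfies $\rho_0(0)>\rho_0(z_*)>\rho_0(1)$.

**Theorem 1.** Let $T,g,\nu_h>0$, $\nu_z\ge0$ and $f\in\mathbb R$. Let $\rho_0$ be a three-layer profile, and let $m$ be smooth and positive on its range. There is a force $F\in C^\infty([0,T]\times\overline\Omega)$, vanishing near $t=0$, such that (PE) with
$$Q=0,\qquad \mathbf v|_{t=0}=0,\qquad \rho|_{t=0}=\rho_0(z)$$
has a unique smooth solution $(\mathbf v,\rho)$ on $[0,T)$, with the following properties.

**(a)** It is independent of $y$ and extends smoothly to $t=T$ away from the plane $x=0$. The functions $\mathbf v,\nabla\mathbf v,w,\rho$ are bounded.

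**(b)** $\partial_z\rho\le0$ everywhere.

**(c)** For every $q>1$ there is $c>0$ such that, for $t$ close to $T$,
$$\min\big\{\|\partial_z\rho(t)\|_{L^\infty},\ \|\partial_x\rho(t)\|_{L^q},\ \|\mathbf v(t)\|_{H^2}\big\}\ge \exp\big(c\,|\log(T-t)|^3\big).$$
The limit $\rho(T)$ has no continuous extension to $x=0$.

If $f=0$, the second components of $\mathbf v$ and $F$ vanish, so the solution is two-dimensional.

**Theorem 2.** If in addition $m\equiv1$ and $f=0$, there is a heat source $Q\in C^\infty([0,T]\times\overline\Omega)$ for which the solution with $F=0$ and the same initial data satisfies (a) and (c).

In both theorems $\rho\notin L^\infty(0,T;H^1)$ and $\mathbf v\notin L^2(0,T;H^2)$. The solution therefore leaves the class of strong solutions of [7]. No a priori estimate that tolerates smooth forcing can extend the Cao–Li–Titi theory to zero diffusivity.

The theorems do not settle the unforced problem $F=Q=0$, and they do not cover no-slip lids. The force is not claimed to be small.

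### Idea of the proof

Near $x=0$ the flow varies much faster horizontally than vertically, so horizontal viscosity balances the pressure gradient. In suitable units this gives $w_{zz}\approx\rho-\rho_0$. Thus $w$ is no smoother in $x$ than $\rho$, and it acts on the whole water column.

Consider two sharp fronts $z=\eta_1(t,x)$ and $z=\eta_2(t,x)$, each monotone in $x$. A horizontally uniform shear $S(t,z)$ lets us prescribe the horizontal velocity $c_i$ on each front. The fronts then obey a semilinear system
$$(\partial_t+c_i\partial_x)\eta_i=V_i(\eta_1,\eta_2).$$
We repeat the following cycle.

1. Compress front 1 horizontally, which steepens it, and stretch front 2.
2. Wait while gravity copies the steep slope onto front 2.
3. Stretch front 1 by more than it was compressed.
4. Wait while the slope is copied back.

After a cycle both fronts are steeper and thinner. In cycle $n$ the horizontal scale is $e^{-n^3}$, and the required shear has about that size. Its vertical and time scales are at least $e^{-O(n^2)}$. The shear is therefore smooth up to the final time. Most of the proof consists of correcting this picture until the error in (PE) vanishes to infinite order.

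The general strategy of constructing a singular solution whose residual is a smooth force follows Córdoba and Martínez-Zoroa [10]; see also [1, 18]. Those constructions use oscillatory perturbations, and ours does not. The combination $\operatorname{div}_h\mathbf v+\int\rho\,dz$ behind our leading balance is the good unknown of Cao, Li and Titi [6]. We also use Borel's summation method and a Taylor splitting familiar from Sternberg's linearization theorem. The proof does not rely on any of the cited results.

## 2. Conventions

**Normalization.** Dividing the momentum equation by $\nu_h$ and rescaling $\rho,p,m,F,Q$, we may assume $\nu_h=g=1$. Write $\nu=\nu_z$. We seek solutions independent of $y$, with $\mathbf v=(u,v)$. Put $D=\partial_t+u\partial_x+w\partial_z$ and
$$\mathcal N_1=m(\rho)(Du-fv)-\nu u_{zz},\qquad \mathcal N_2=m(\rho)(Dv+fu)-\nu v_{zz}.$$
The momentum equations read
$$F_1=\mathcal N_1+p_x-u_{xx},\qquad F_2=\mathcal N_2-v_{xx}.\tag{2.1}$$

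**The profile.** Let $a_1,a_2>0$ be the masses, and $z_1,z_2$ the barycentres, of $-\rho_0'\,dz$ on $(0,z_*)$ and $(z_*,1)$. Then
$$\rho_0(z)=\rho_0(1)+\sum_{i=1}^2a_i\Phi_i\Big(\frac{z-z_i}2\Big).$$
Here $\Phi_i$ decreases from $1$ to $0$, $\operatorname{supp}\Phi_i'\subset(-\frac12,\frac12)$, and
$$\int_{-1}^1\big(\Phi_i(Y)-\mathbf 1_{Y<0}\big)\,dY=0.\tag{2.2}$$
Fix $h>0$ such that $\rho_0$ is constant on $[0,h]$ and on $[1-h,1]$, and the points $0,z_1,z_*,z_2,1$ are more than $3h$ apart.

**Scales.** For large $n$, and for $t$ close to $T$, put
$$t_n=T-2^{-n},\qquad R_n=e^{-n^3},\qquad \mathcal B_n=[t_n,T)\times[-R_n,R_n],\qquad \Sigma_n=\mathcal B_n\setminus\mathcal B_{n+1},$$
$$\Gamma(t)=\exp\Big(-\big(\log_2\tfrac1{T-t}-1\big)^3\Big),\qquad \ell(t,x)=|x|+\Gamma(t).$$
The function $\Gamma$ decreases, and $R_n\le\Gamma\le R_{n-1}$ on $[t_n,t_{n+1}]$. On $\Sigma_n$ we have $R_{n+1}\le\ell\le2R_{n-1}$, so $\ell=R_ne^{O(n^2)}$ there.

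Write $\varphi\preceq\ell^\mu$ if $|\varphi|\le C_\epsilon\ell^{\mu-\epsilon}$ for every $\epsilon>0$. We use the same notation with other small quantities in place of $\ell$. On $\Sigma_n$, factors $e^{O(n^2)}$ do not affect such bounds.

**Symbols.** Until Section 6, functions are defined for $(t,x)$ in some box $\mathcal B_N$, and we increase $N$ when convenient. They may also depend on $z\in[0,1]$ or $Y\in[-1,1]$. A smooth function $\varphi$ belongs to $\mathcal S^\mu$ if
$$\partial_x^k\partial^\alpha\varphi\preceq\ell^{\mu-k}$$
for all $k$ and all derivatives $\partial^\alpha$ in the other variables, time included.

We have $\mathcal S^\mu\mathcal S^{\mu'}\subset\mathcal S^{\mu+\mu'}$. Smooth functions of bounded elements of $\mathcal S^0$ lie in $\mathcal S^0$. A function is *flat* if it lies in every $\mathcal S^\mu$. All derivatives of a flat function are bounded.

**Cutoffs.** Fix an even $\chi\in C_c^\infty(-2,2)$, nonincreasing on $[0,\infty)$ and equal to $1$ on $[-1,1]$. Put
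$$\zeta(t,x)=\chi\big(x/\Gamma(t)\big),\qquad \chi_n(t,x)=\chi\big(2^{n+1}(T-t)\big)\,\chi(2x/R_n).$$
Then $\zeta\in\mathcal S^0$. The function $\chi_n$ vanishes off $\mathcal B_n$, equals $1$ on $\mathcal B_{n+1}$, and satisfies the $\mathcal S^0$ bounds uniformly in $n$.

## 3. Two fronts that steepen each other

Let $G(z,z')=\min(z,z')-zz'$ be the Dirichlet Green function of $-\partial_z^2$ on $(0,1)$. For $|\eta_i-z_i|\le h$ define
$$V_i(\eta_1,\eta_2)=-\int_0^1G(\eta_i,z')\Big(\rho_0(1)+\sum_ja_j\mathbf 1_{z'<\eta_j}-\rho_0(z')\Big)dz'.$$
These functions are smooth, and
$$\partial_jV_i=-a_jG(\eta_1,\eta_2)\le-c<0\qquad(j\ne i).\tag{3.1}$$

**Proposition 3.** There are functions $c_i,\theta_i,\eta_i$ of $(t,x)$, for $i=1,2$, such that the following hold with $L_i=\partial_t+c_i\partial_x$.

1. $c_i\in\mathcal S^1$, and $c_i=0$ for $|x|\ge\Gamma(t)$.
2. $\partial_t\theta_i+\partial_x(c_i\theta_i)=0$, $\ \theta_i>0$, $\ \theta_i\in\mathcal S^{1/2}$ and $1/\theta_i\in\mathcal S^{-1/2}$.
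3. $L_i\eta_i=V_i(\eta_1,\eta_2)$, $\ |\eta_i-z_i|\le h$, $\ \eta_i\in\mathcal S^0$ and $1/\partial_x\eta_i\in\mathcal S^1$.
4. For every $\mu>0$ and $\varphi(t,x,Y)\in\mathcal S^\mu$ there is $\omega\in\mathcal S^\mu$ with $L_i\omega=\varphi$.

**Proof.** We work on $\mathcal B_{n_0}$ with $n_0$ large.

*Step 1: the velocities.* Fix a smooth bounded odd function $b$, constant near $\pm\infty$, with $0\le b'\le1$ and $b(s)=s$ on $[-1,1]$. Put
$$d_n=\frac{R_n}{2n},\qquad M_n=\frac{d_n}{R_{n+1}},\qquad X_n(x)=d_n\,b(x/d_n)\,\chi(2x/R_n).$$
Then $X_n(x)=x$ for $|x|\le d_n$, and $X_n=0$ for $|x|\ge R_n$. Also
$$-C/n\le X_n'\le1,\qquad |X_n^{(k)}|\le C_kd_n^{1-k},\tag{3.2}$$
$$\log M_n=3n^2+O(n),\qquad \Pi_n:=\prod_{n_0\le j<n}M_j=R_n^{-1}e^{O(n^2)}.$$

Call $[t_n,t_{n+1}]$ *stage $n$*, and divide it into four equal quarters. In this stage set $c_i=\alpha_i(t)X_n(x)$. On each quarter, $\alpha_i$ is a multiple of a fixed nonnegative bump function, rescaled to that quarter, with the following integrals.

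| quarter | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $\int\alpha_1\,dt$ | $-\log M_n$ | $0$ | $\frac32\log M_n$ | $0$ |
| $\int\alpha_2\,dt$ | $\frac12\log M_n$ | $0$ | $0$ | $0$ |

Item 1 follows.

The flow of $c_i$ between two times of stage $n$ is the flow of $X_n$ for a time $O(n^2)$. It preserves $[-R_n,R_n]$ and fixes all other points. By (3.2) and the variational equations, on $[-R_n,R_n]$ it has the following property.

**(F)** Its $x$-derivative is $e^{O(n^2)}$, from above and below. Each space-time derivative containing exactly $k$ $x$-derivatives is at most $R_n^{1-k}e^{O(n^2)}$ in absolute value.

*Step 2: the thickness.* Let $A_i$ solve $L_iA_i=0$ with $A_i(t_{n_0},x)=x$, and set $\theta_i=\partial_xA_i$. This gives the conservation law in item 2.

Over the whole of stage $n$, each $\alpha_i$ has integral $\frac12\log M_n$. So the backward flow over the stage is $x\mapsto M_n^{-1/2}x$ on $[-d_n,d_n]$. By induction,
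$$A_i(t_n,x)=\Pi_n^{-1/2}x\qquad\text{for }|x|\le R_n.\tag{3.3}$$
Points with $|x|>R_{n+1}$ do not move after $t_{n+1}$. Hence on $\Sigma_n$ the function $A_i$ is $\Pi_n^{-1/2}$ times a flow map of stage $n$. By (F), $A_i\in\mathcal S^{3/2}$ and $\theta_i\ge R_n^{1/2}e^{-O(n^2)}$ on $\Sigma_n$. This proves item 2.

*Step 3: upper bounds for the fronts.* Solve the semilinear system $L_i\eta_i=V_i(\eta_1,\eta_2)$ with
$$\eta_1(t_{n_0},x)=z_1+x,\qquad \eta_2(t_{n_0},x)=z_2-x.$$
No boundary data are needed, since $c_i=0$ at $x=\pm R_{n_0}$. Integration along characteristics gives $|\eta_i-z_i|\le R_{n_0}+C2^{-n_0}<h$. So the solution exists and is smooth on $\mathcal B_{n_0}$.

Let $\lambda(t)=\max_i\sup_x(-\partial_xc_i)\ge0$ and $\Lambda(t)=\exp\int_{t_{n_0}}^t\lambda$. By (3.2) and the table, the integral of $\lambda$ over stage $n$ is $\log M_n+O(n)$. Hence in stage $n$
$$\Lambda=R_n^{-1}e^{O(n^2)},\qquad |\partial_x^jc_i|\le\Lambda^{j-1}e^{O(n^2)}.$$

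We claim that $\Xi_k:=\Lambda^{-k}\max_i\sup_x|\partial_x^k\eta_i|\le e^{C_kn^2}$ in stage $n$. Differentiating the equation $k$ times gives
$$L_i\partial_x^k\eta_i=-k(\partial_xc_i)\,\partial_x^k\eta_i+\sum_j\partial_jV_i\;\partial_x^k\eta_j+\text{(lower terms)}.$$
The lower terms are of two kinds. The first are multiples of $\partial_x^{k-j+1}c_i\,\partial_x^j\eta_i$ with $1\le j<k$. The second are bounded multiples of products of lower derivatives of $\eta$, of total order $k$. By induction on $k$, both kinds are at most $\Lambda^ke^{O(n^2)}$. The weight $\Lambda^{-k}$ compensates the first term on the right, so
$$\Xi_k(t)\le C+\int_{t_{n_0}}^t\big(C\,\Xi_k+e^{O(n^2)}\big)dt'.$$
Gronwall's inequality proves the claim.

Thus $|\partial_x^k\eta_i|\le R_n^{-k}e^{O(n^2)}$ in stage $n$. On the rest of $\Sigma_n$ the equation is the ODE $\partial_t\eta=V(\eta)$, which preserves these bounds. Time derivatives are read off from the equation. Hence $\eta_i\in\mathcal S^0$.

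*Step 4: lower bounds for the slopes.* Put $y_1=\partial_x\eta_1$ and $y_2=-\partial_x\eta_2$. By (3.1), for $j\ne i$,
$$L_iy_i=(-\partial_xc_i+\partial_iV_i)\,y_i+|\partial_jV_i|\,y_j .$$
This system is cooperative, so both $y_i$ stay positive, and
$$L_iy_i\ge(-\partial_xc_i-C)\,y_i+c\,y_j.\tag{3.4}$$
Let $\underline y_n=\min_i\min_{|x|\le R_n}y_i(t_n,x)$. We follow stage $n$ on the interval $|x|\le R_{n+1}$.

- The first quarter compresses $[-d_n,d_n]$ linearly onto this interval. At its end, $y_1\ge cM_n\underline y_n$.
- In the second quarter $c_1=c_2=0$, so this bound persists with a smaller $c$. By (3.4), $y_2\ge c2^{-n}M_n\underline y_n$ at its end.
- The bound on $y_2$ persists through the last two quarters, where $c_2=0$.
- In the fourth quarter $c_1=0$. By (3.4), $y_1\ge c4^{-n}M_n\underline y_n$ at its end.

Therefore $\underline y_{n+1}\ge c4^{-n}M_n\underline y_n$, and so $\underline y_n\ge R_n^{-1}e^{-O(n^2)}$. Integrating (3.4) along characteristics from time $t_n$ gives $y_i\ge e^{-O(n^2)}\underline y_n$ on $\Sigma_n$. Thus $1/y_i\preceq\ell$. With Step 3 this proves item 3.

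*Step 5: solving $L_i\omega=\varphi$.* Drop the index $i$. Let $\varphi_n=(\chi_n-\chi_{n+1})\varphi$, which vanishes off $\Sigma_n\cup\Sigma_{n+1}$. Let $\omega_n$ solve $L\omega_n=\varphi_n$ and vanish for $t\le t_n$. Then $\omega_n$ vanishes off $\mathcal B_n$.

On the closure of $\Sigma_n\cup\Sigma_{n+1}$, only the flows of stages $n$ and $n+1$ enter the formula for $\omega_n$. By (F), $\omega_n$ satisfies the $\mathcal S^\mu$ bounds there, uniformly in $n$. On $\mathcal B_{n+2}$ we have $L\omega_n=0$. So (3.3) gives $\omega_n=W_n(A,Y)$ on $\mathcal B_{n+2}$, where
$$\partial_A^jW_n\preceq R_n^{\mu-3j/2}.\tag{3.5}$$
Here and below the same bounds hold after differentiation in $Y$.

Let $j_*$ be the least integer with $3j_*/2\ge\mu$. Let $\pi_n$ be the Taylor polynomial of $W_n$ at $A=0$ of degree $j_*-1$. Define
$$\omega=\sum_{n\ge N}\big(\omega_n-\pi_n(A,Y)\big).$$
Since $LA=0$, we have $L\omega=\varphi$ on $\mathcal B_{N+1}$. It remains to estimate the sum on a shell $\Sigma_k$.

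Consider first $n\ge k-1$. Only $\omega_{k-1}$ and $\omega_k$ are nonzero on $\Sigma_k$, and they obey the required bounds. For $j<j_*$ the exponent in (3.5) is positive. So the coefficients of $A^j$ in the polynomials $\pi_n$ have a sum $\preceq R_k^{\mu-3j/2}$. This suffices, because $A\in\mathcal S^{3/2}$.

Now let $n\le k-2$. For $j\ge j_*$ the exponent in (3.5) is nonpositive, so $R_n$ may be replaced by $R_k$. For $j<j_*$ we use Taylor's formula and $A\preceq R_k^{3/2}$. In both cases
$$\partial_A^j(W_n-\pi_n)\preceq R_k^{\mu-3j/2}\quad\text{on }\Sigma_k,$$
uniformly in $n$. By the chain rule each term obeys the $\mathcal S^\mu$ bounds. There are fewer than $k$ such terms, and this factor is harmless. ∎

## 4. Calculus in thin layers

*Layer $i$* is the set of points
$$z=Z_i(t,x,Y):=\eta_i+Y\theta_i,\qquad |Y|\le1.$$
On a small box $\theta_i\le h$, so the two layers occupy disjoint ranges of heights. We often drop the index $i$, and we write $\hat\varphi(t,x,Y)=\varphi(t,x,Z)$.

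By Proposition 3, $Z\in\mathcal S^0$ and $Z_x/\eta_x-1\in\mathcal S^{1/2}$. Hence $1/Z_x\in\mathcal S^1$. So $(t,z,Y)$ are also coordinates on the layer, and we write $x=\gamma(t,z,Y)$. In terms of $(t,x,Y)$, the coordinate vector fields of this second system are
$$\partial_t-\frac{Z_t}{Z_x}\partial_x,\qquad \frac1{Z_x}\partial_x,\qquad \partial_Y-\frac{\theta}{Z_x}\partial_x .$$
They preserve every $\mathcal S^\mu$. Using the chain rule for the converse, we obtain
$$\hat\varphi\in\mathcal S^\mu\iff\text{all derivatives of }\varphi\text{ in the coordinates }(t,z,Y)\text{ are }\preceq\ell^\mu.\tag{4.1}$$
In particular, all derivatives of $\gamma$ are $\preceq\ell$, and all derivatives of $\gamma_Y$ are $\preceq\ell^{3/2}$. Consequently:

**(H)** A horizontal line meets a layer in an interval of length $\preceq\ell^{3/2}$, on which $\ell$ varies by at most a factor $2$.

**Definition.** A smooth function $\varphi(t,x,z)$ belongs to $\mathcal A^\mu$ if it satisfies the $\mathcal S^\mu$ bounds outside the layers and $\hat\varphi\in\mathcal S^\mu$ in each layer. We also set
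$$\mathcal U^\mu=\{U\in\mathcal A^{\mu+1}:\ U_x\in\mathcal A^\mu\}.$$

**Lemma 4.**

1. $\mathcal S^\mu\subset\mathcal A^\mu$ and $\mathcal A^\mu\mathcal A^{\mu'}\subset\mathcal A^{\mu+\mu'}$. The operators $\partial_t,\partial_z$ lower the order by at most $\frac12$, and $\partial_x$ lowers it by at most $\frac32$. A function in every $\mathcal A^\mu$ is flat.
2. If $\varphi\in\mathcal A^\mu$, then $\int_0^z\varphi\in\mathcal A^\mu$. If $\varphi$ also vanishes outside the layers, then $\int_0^z\varphi\in\mathcal A^{\mu+1/2}$.
3. If $U\in\mathcal U^\mu$, then $U_t,U_z\in\mathcal A^{\mu+1}$ and $U_{zz}\in\mathcal A^{\mu+1/2}$.

**Proof.** In a layer, the Eulerian derivatives $\partial_z,\partial_t,\partial_x$ become
$$\theta^{-1}\partial_Y,\qquad \partial_t-Z_t\theta^{-1}\partial_Y,\qquad \partial_x-Z_x\theta^{-1}\partial_Y.$$
With the chain rule this gives item 1.

For item 2, split the integral at the heights $\eta_i\pm\theta_i\in\mathcal S^0$. The pieces outside the layers obey the $\mathcal S^\mu$ bounds. A piece inside a layer equals $\theta\int\hat\varphi\,dY$, which has order $\mu+\frac12$.

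For item 3, use the identities $\widehat{U_z}=(\partial_x\hat U-\widehat{U_x})/Z_x$ and $\widehat{U_t}=\partial_t\hat U-Z_t\widehat{U_z}$, and then item 1. ∎

We also need a horizontal antiderivative within these classes. For a smooth function $s(t,x)$, let $[s]_i$ be the function of $(t,z)$ defined by
$$[s]_i\big(t,\eta_i(t,x)\big)=\zeta(t,x)\,s(t,x),$$
and by $0$ at all other heights. If $s\in\mathcal S^\mu$ with $\mu>0$, then all derivatives of $[s]_i$ are $\preceq\Gamma^\mu$ by (4.1). Hence $[s]_i\in\mathcal S^\mu$.

Put $I_0\varphi=\int_0^x\varphi\,dx'$ and
$$I\varphi=I_0\varphi-\sum_i\big[(I_0\varphi)|_{z=\eta_i}\big]_i .$$
Then
$$\partial_xI\varphi=\varphi,\qquad (I\varphi)|_{z=\eta_i}=(1-\zeta)\,(I_0\varphi)|_{z=\eta_i}.\tag{4.2}$$

**Lemma 5.** For $\mu\ge0$, the operator $I$ maps $\mathcal A^\mu$ into $\mathcal U^\mu$.

**Proof.** Call an integral $\int_{x_1}^{x_2}\varphi(t,x',z)\,dx'$ *elementary* if it is of one of the following two types. Let $\ell_*$ be the maximum of $\ell$ on the segment.

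*Type I.* The endpoints are $\gamma(t,z,Y_1)$ and $\gamma(t,z,Y_2)$, where each $Y_j$ is $0$, $\pm1$ or the variable $Y$. The integral equals $\int_{Y_1}^{Y_2}\varphi\,\gamma_Y\,dY$. By (4.1) and (H), its $(t,z,Y)$-derivatives are $\preceq\ell_*^{\mu+3/2}$.

*Type II.* The open segment avoids the layers, and each endpoint is $0$, the variable $x$, or $\gamma(t,z,\pm1)$. Its $(t,z)$-derivatives are $\preceq\ell_*^{\mu+1}$. Indeed, Leibniz's rule gives integrals bounded by $C\int\ell^{\mu-\epsilon}dx'\le C\ell_*^{\mu+1-\epsilon}$, plus boundary terms. In a boundary term, $k$ $x$-derivatives on $\varphi$ come with $k+1$ factors that are derivatives of $\gamma$, each $\preceq\ell$.

Let $\gamma_0=\gamma(t,z,0)$. By definition,
$$I\varphi=\int_0^x\varphi-\zeta(t,\gamma_0)\int_0^{\gamma_0}\varphi,$$
where the last term is absent unless $\gamma_0$ is defined and $|\gamma_0|\le2\Gamma$.

If $(t,0,z)$ lies in a layer, then $|\gamma_0|<\Gamma$ by (H). Near such $(t,z)$ we have $I\varphi=\int_{\gamma_0}^x\varphi$, a sum of at most two elementary integrals. Otherwise each of the two displayed integrals is a sum of at most three elementary ones, and all derivatives of the term containing $\zeta$ are $\preceq\Gamma^{\mu+1}$.

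In all cases $\ell_*\le3\ell(t,x)$. At points of a layer, (4.1) now gives $\widehat{I\varphi}\in\mathcal S^{\mu+1}$. Outside the layers we have bounded the $(t,z)$-derivatives. The remaining derivatives there are derivatives of $\partial_xI\varphi=\varphi$. ∎

Finally, let $\mathcal P\varphi=\varphi-\int_0^1\varphi\,dz$. Fix $\beta\in C_c^\infty(z_*-h,z_*+h)$ with integral $1$. If $\int_0^1U_x\,dz=0$, put
$$U^\natural=U-\beta(z)\int_0^1U\,dz .$$
Then $U^\natural$ has vertical mean zero and the same $x$-derivative as $U$. It equals $U$ in the layers and near the lids. If $U\in\mathcal U^\mu$, then $U^\natural\in\mathcal U^\mu$.

## 5. A solution to infinite order

The unknowns are $u$, $v$ and two labels $r_i(t,x,Y)$ with $r_i-Y\in\mathcal S^{1/2}$. They determine
$$w=-\int_0^zu_x,\qquad \rho=\rho_0(1)+\sum_ia_i\Phi_i(r_i).$$
Here $\Phi_i(r_i)$ is extended by $1$ below layer $i$ and by $0$ above it. On a small box this extension is smooth, and $\rho\in\mathcal A^0$.

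The residuals are
$$E_1=\mathcal P\Big(u_x+\int_0^z(\rho-\rho_0)-I\mathcal N_1\Big),\qquad E_2=v_x-I\mathcal N_2,\qquad \mathcal T_i=Dr_i .$$
Let $P(t,x)$ be the vertical mean of the expression in parentheses, and put $p=P-\int_0^z\rho$. Then (2.1) gives
$$F_1=-\partial_xE_1,\qquad F_2=-\partial_xE_2.\tag{5.1}$$

In layer coordinates,
$$\mathcal T_i=\partial_tr_i+\hat u\,\partial_xr_i+\mathcal W_i\,\partial_Yr_i,\qquad \mathcal W_i=\theta_i^{-1}\big(\hat w-\partial_tZ_i-\hat u\,\partial_xZ_i\big).$$
Using $w_z=-u_x$ and the conservation law for $\theta_i$, we find
$$\partial_Y\mathcal W_i=-\theta_i^{-1}\,\partial_x\big(\theta_i(\hat u-c_i)\big).\tag{5.2}$$

### 5.1 The first approximation

Take $r_i=Y$ and $v=0$. Let $H_i=\Phi_i((z-\eta_i)/\theta_i)$, so that the density is $\rho^0=\rho_0(1)+\sum a_iH_i$. Put
$$e_0=-\mathcal P\int_0^z(\rho^0-\rho_0).$$
This function is bounded and lies in $\mathcal A^0$.

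Fix a box $\mathcal B_N$ on which $Ie_0$ is defined. Define the shear $S(t,z)$ by
$$S\big(t,\eta_i(t,x)\big)=\chi(2x/R_N)\,\big(c_i-(Ie_0)|_{z=\eta_i}\big),$$
and by $0$ at all other heights. The right side is in $\mathcal S^1$. By (4.1), all derivatives of $S$ at height $\eta_i(t,x)$ are $\preceq\ell(t,x)$. Thus **all derivatives of $S$ are bounded up to $t=T$**. By (4.1) and (H), also $\widehat{S_z}\in\mathcal S^1$ in the layers.

Set $u^0=(Ie_0+S)^\natural$. On a smaller box, $\hat u^0=c_i$ at $Y=0$. Moreover $\partial_Y\hat u^0=\theta_i\widehat{u^0_z}\in\mathcal S^{3/2}$ by Lemma 4. Hence $\hat u^0-c_i\in\mathcal S^{3/2}$.

The vertical velocity satisfies $w^0_{zz}=\rho^0-\rho_0$ and vanishes on the lids. By item 3 of Proposition 3,
$$\theta_i\mathcal W_i|_{Y=0}=w^0|_{z=\eta_i}-V_i=-\sum_ja_j\theta_j\int_{-1}^1G(\eta_i,\eta_j+\theta_jY)\big(\Phi_j(Y)-\mathbf 1_{Y<0}\big)dY .$$
On each of the intervals $Y<0$ and $Y>0$, the kernel equals $G(\eta_i,\eta_j)$ plus $\theta_jY$ times an element of $\mathcal S^0$. The constant term drops out by (2.2). So the expression lies in $\mathcal S^1$, and (5.2) gives $\mathcal W_i\in\mathcal S^{1/2}$.

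Call $(u,v,r_1,r_2)$ *admissible* if:

- $u-u^0\in\mathcal U^1$, $\ v\in\mathcal U^1$ and $r_i-Y\in\mathcal S^{1/2}$;
- $\int_0^1u\,dz=0$;
- $u$ and $v$ are independent of $z$ on $[0,h]$ and on $[1-h,1]$.

By the computation above and Lemma 4, every admissible tuple satisfies
$$\hat u-c_i\in\mathcal S^{3/2},\qquad \mathcal W_i\in\mathcal S^{1/2},\tag{5.3}$$
$$u,\ v,\ w,\ \nabla_{t,x,z}u,\ \nabla_{t,x,z}v,\ u_{zz},\ v_{zz},\ \mathcal N_1,\ \mathcal N_2\in\mathcal A^0.\tag{5.4}$$

Say that an admissible tuple has *accuracy $\mu$* if $\mathcal T_i\in\mathcal S^\mu$ and $E_1,E_2\in\mathcal A^{\mu+1/2}$. For the first approximation, $\mathcal T_i=\mathcal W_i$, $E_1=-\mathcal PI\mathcal N_1$ and $E_2=-I\mathcal N_2$. It therefore has accuracy $\frac12$.

### 5.2 Improving the accuracy

**Proposition 6.** Let an admissible tuple have accuracy $\mu\ge\frac12$, and put $\sigma=\mu+\frac12$. There are corrections $\delta r_i\in\mathcal S^\mu$ and $\delta u,\delta v\in\mathcal U^\sigma$ that give an admissible tuple of accuracy $\mu+\frac12$.

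**Proof.** *Step 1: linearization.* Consider any corrections of these orders, with $\int_0^1\delta u\,dz=0$. The change of density vanishes outside the layers. In layer $i$ it equals $a_i\Phi_i'(Y)\delta r_i$ modulo $\mathcal S^{\mu+1/2}$.

By (5.4) and Lemma 4, $\delta\mathcal N_j\in\mathcal A^\mu$. Hence $I\delta\mathcal N_j\in\mathcal A^{\mu+1}$. By item 2 of Lemma 4, the new $E_1,E_2$ lie in $\mathcal A^{\mu+1}$ provided
$$\partial_x\delta u=-E_1-\mathcal P\int_0^z\sum_ja_j\Phi_j'(Y)\,\delta r_j,\qquad \partial_x\delta v=-E_2.\tag{5.5}$$
The $j$th summand is extended by zero outside layer $j$. We take $\delta v=-IE_2$.

The change of the transport residual is
$$\partial_t\delta r_i+\hat u\,\partial_x\delta r_i+\mathcal W_i\,\partial_Y\delta r_i+\delta\hat u\;\partial_x(r_i+\delta r_i)+\delta\mathcal W_i\;\partial_Y(r_i+\delta r_i).$$
Here $\delta\mathcal W_i\in\mathcal S^\mu$, and $\partial_Y\delta\mathcal W_i\in\mathcal S^\sigma$ by (5.2). By (5.3), modulo $\mathcal S^\sigma$ the new transport residual equals
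$$\mathcal T_i+L_i\delta r_i+\theta_i^{-1}K_i(\delta u),\tag{5.6}$$
where
$$K_i(U)=-\int_0^{\eta_i}U_x\,dz-(\partial_x\eta_i)\,U|_{z=\eta_i}.$$
The operator $K_i$ maps $\mathcal U^\sigma$ into $\mathcal S^\sigma$. We must satisfy (5.5) and make (5.6) lie in $\mathcal S^\sigma$. We do so with $\delta=\delta'+\delta''$.

*Step 2: correcting the labels.* By item 4 of Proposition 3, choose $\delta'r_i\in\mathcal S^\mu$ with $L_i\delta'r_i=-\mathcal T_i$. Let $e'\in\mathcal A^\sigma$ be the right side of the first equation in (5.5), with $\delta'r_j$ in place of $\delta r_j$. Put $\delta'u=(Ie')^\natural$.

What remains of (5.6) is $k_i/\theta_i$, where $k_i=K_i(\delta'u)\in\mathcal S^\sigma$ depends only on $(t,x)$. We remove it by moving the fronts where $|x|\ge\Gamma$, and by adding a shear for the part $|x|\le2\Gamma$.

*Step 3: the effect of moving the fronts.* Let $\xi_i(t,x)\in\mathcal S^\sigma$ vanish for $|x|\le\Gamma(t)$, and let $s_i(t,x)\in\mathcal S^{\sigma+1}$. Set
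$$\delta''r_i=-\frac{\xi_i}{\theta_i},\qquad e=\sum_ja_j\xi_j(H_j-\eta_j),\qquad \delta''u=\Big(Ie+\sum_j[s_j]_j\Big)^\natural .$$
We have $\partial_zH_j=\Phi_j'/\theta_j$, and $\int_0^1H_j\,dz=\eta_j$ by (2.2). So this pair solves the first equation of (5.5) with $E_1$ replaced by $0$. Since $c_i\xi_i\equiv0$,
$$\theta_iL_i\delta''r_i=-\partial_t\xi_i-\partial_x(c_i\xi_i)=-\partial_t\xi_i .$$

We now compute $K_i(\delta''u)$. First, $\int_0^{\eta_i}H_j\,dz=\min(\eta_i,\eta_j)$ modulo $\mathcal S^{1/2}$.

Next, for $|x|\ge\Gamma(t)$, consider the horizontal segment at height $\eta_i(t,x)$ from $0$ to $x$. By (H) it starts outside the layers. Until it enters layer $i$, each $H_j$ equals a constant $\epsilon_{ij}\in\{0,1\}$ that depends only on $i$, $j$ and the sign of $x$. Replacing $H_j$ by $\epsilon_{ij}$ on the whole segment changes $I_0e$ by a Type I integral, of order $\sigma+\frac32$.

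By (4.2) we conclude that
$$K_i(\delta''u)=(\mathcal K\xi)_i-\zeta s_i\,\partial_x\eta_i\quad\text{modulo }\mathcal S^{\sigma+1/2},$$
where
$$(\mathcal K\xi)_i=-\sum_ja_jG(\eta_i,\eta_j)\,\xi_j-(1-\zeta)\,\partial_x\eta_i\sum_ja_j\int_0^x(\epsilon_{ij}-\eta_j)\,\xi_j\,dx'.$$
So (5.6) lies in $\mathcal S^\sigma$ if
$$-\partial_t\xi_i+(\mathcal K\xi)_i+k_i-\zeta s_i\,\partial_x\eta_i=0.$$
We achieve this on a box $\mathcal B_N$ by solving
$$\partial_t\xi=(1-\zeta)(\mathcal K\xi+k),\qquad \xi(t_N,\cdot)=0,\tag{5.7}$$
and setting $s_i=(\mathcal K\xi+k)_i/\partial_x\eta_i$.

*Step 4: estimates for (5.7).* This is a linear ODE in $C^j[0,R_N]$ and in $C^j[-R_N,0]$, for every $j$. Since $\Gamma$ decreases, its solution vanishes for $|x|\le\Gamma(t)$. It is therefore smooth on the whole box. On the support of $1-\zeta$ we have $|x|\le\ell\le2|x|$.

Fix $x>0$; the case $x<0$ is the same. Let $\Xi(t)=\int_0^x|\xi|\,dx'$. Each $\eta_i$ is monotone in $x$ with values in $(0,1)$, so $\int_0^x|\partial_x\eta_i|\,dx'\le1$. Hence
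$$\Xi'\le C\,\Xi+C_\epsilon x^{\sigma+1-\epsilon},$$
and so $\Xi\preceq x^{\sigma+1}$. The nonlocal term in $\mathcal K\xi$ is therefore $\preceq x^\sigma$.

At fixed $x$, the derivative $\partial_x^j\xi$ solves a linear ODE in $t$ with bounded coefficients. Its source involves only $k$, the integrals just estimated, and lower $x$-derivatives of $\xi$. By induction on $j$, the source is $\preceq x^{\sigma-j}$, and hence so is $\partial_x^j\xi$. Time derivatives follow from (5.7). Thus $\xi\in\mathcal S^\sigma$ and $s_i\in\mathcal S^{\sigma+1}$, as required.

Finally, $\mathcal N_j$, $E_j$, $e'$ and $e$ are independent of $z$ on $[0,h]$ and on $[1-h,1]$. The operations $I$ and $\natural$ preserve this property, and $[s_j]_j$ vanishes there. Since $\sigma\ge1$, the new tuple is admissible. ∎

### 5.3 Summation and exact transport

Apply Proposition 6 with $\mu=j/2$ for $j=1,2,\dots$, and call the corrections $\delta_j$. Each component of $\delta_j$ has order at least $j/2$.

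The cutoffs $\chi_n$ are uniformly bounded in $\mathcal S^0$, and $\sup_{\mathcal B_n}\ell\to0$. So we can choose $n_j\uparrow\infty$ with two properties. First, $\delta_j$ is defined on $\mathcal B_{n_j}$. Second, all derivatives of $\chi_{n_j}\delta_j$ of order at most $j$ satisfy the defining bounds of order $j/2-1$, with $\epsilon=0$ and constant $2^{-j}$.

Add the locally finite sum $\sum_j\chi_{n_j}\delta_j$ to the first approximation. For every $k$, on a small enough box, the result differs from the tuple of accuracy $k/2$ by terms of order $k/2-1$. It is therefore admissible. By Lemmas 4 and 5, the operations defining the residuals lose only a fixed number of orders. So $E_1$, $E_2$ and $\mathcal T_i$ are flat. By (5.1), $F$ is flat.

We now remove the transport residual. Let $\psi=-\int_0^zu$, so that $u=-\psi_z$ and $w=\psi_x$. The function $\psi$ vanishes on both lids and is affine in $z$ near them. For $|r|\le\frac34$, the level set $\{r_i=r\}$ is a graph $z=Z_i^*(t,x,r)$, with
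$$Z_i^*-\eta_i-r\theta_i\in\mathcal S^1.\tag{5.8}$$
The defect
$$\mathcal D_i(t,x,r)=\partial_tZ_i^*-\partial_x\big[\psi(t,x,Z_i^*)\big]=-\mathcal T_i\;\partial_rZ_i^*$$
is flat. Choose $\beta_*\in C_c^\infty(-\frac34,\frac34)$ equal to $1$ on $[-\frac12,\frac12]$. In layer $i$, add to $\psi$ the flat function
$$\beta_*(r)\int_0^x\mathcal D_i(t,x',r)\,dx'\,\Big|_{r=r_i}.$$
The force changes by a flat function, so it remains flat. Now
$$\partial_tZ_i^*=\partial_x\big[\psi(t,x,Z_i^*)\big]\qquad\text{for }|r|\le\tfrac12.\tag{5.9}$$
This says that the level surfaces move with the fluid. Hence $D\rho=0$.

We have obtained, on a box, an exact solution of (PE) with $Q=0$ and a flat force. If $f=0$, then $v=0$ and $E_2=0$ at every step.

## 6. Proofs of the theorems

Call a smooth function *regular* if all its derivatives are bounded outside each box $\mathcal B_n$. All functions in the classes $\mathcal S^\mu$ and $\mathcal A^\mu$ are regular on their domains. Write $\langle\cdot\rangle$ for the average over $x\in\mathbb T$.

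### Proof of Theorem 1

*Extending the density.* Choose compact intervals $J_i\subset(-\frac12,\frac12)$ containing $\operatorname{supp}\Phi_i'$ in their interiors, such that $z_1+2J_1\subset(0,z_*)$ and $z_2+2J_2\subset(z_*,1)$. For $N$ large and $(t,x,r)\in[0,T)\times\mathbb T\times J_i$, set
$$B_i(t,r)=\frac{z_i+2r-\langle\chi_NZ_i^*\rangle}{1-\langle\chi_N\rangle},\qquad \tilde Z_i=\chi_NZ_i^*+(1-\chi_N)B_i .$$
All derivatives of $B_i$ are bounded, because $\int\ell^{-\epsilon}dx\le C$. The function $B_i-(z_i+2r)$ and its $r$-derivative are $O(R_N)$.

So for $N$ large, $\tilde Z_i$ is regular, and $\partial_r\tilde Z_i$ is positive and bounded below outside each box. The values of $\tilde Z_1$ and $\tilde Z_2$ lie in compact subsets of $(0,z_*)$ and $(z_*,1)$ respectively. By construction $\langle\tilde Z_i\rangle=z_i+2r$.

Define $\rho=\rho_0(z_i+2r)$ on the surface $z=\tilde Z_i(t,x,r)$, and extend it by constants to the three remaining regions. This density is regular and satisfies (b). It equals $\rho_0$ for $t\le t_N$, and it equals the local density on $\mathcal B_{N+1}$.

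*Extending the velocity.* Put
$$\Psi_i(t,x,r)=\chi_N(t,0)\,\psi\big(t,0,Z_i^*(t,0,r)\big)+\int_0^x\partial_t\tilde Z_i\,dx'.$$
This is periodic in $x$, because $\langle\tilde Z_i\rangle$ does not depend on $t$. By (5.9), it equals $\psi(t,x,Z_i^*)$ on $\mathcal B_{N+1}$. Integrating from $x=\pm R_{N+1}$ shows that it is regular.

Choose $\beta_i\in C_c^\infty(\operatorname{int}J_i)$ equal to $1$ near $\operatorname{supp}\Phi_i'$. Let $\psi_{\rm ext}=\beta_i(r)\Psi_i(t,x,r)$ on the surface $z=\tilde Z_i(t,x,r)$, and let $\psi_{\rm ext}=0$ elsewhere. The global stream function, transverse velocity and pressure are
$$\tilde\psi=\chi_{N+1}\psi+(1-\chi_{N+1})\psi_{\rm ext},\qquad \tilde v=\chi_{N+1}v,\qquad \tilde p=\chi_{N+1}P-\int_0^z\rho .$$

Where $\beta_i(r)=1$, we have $\tilde\psi(t,x,\tilde Z_i)=\Psi_i$ and $\partial_x\Psi_i=\partial_t\tilde Z_i$. So these surfaces move with the fluid. Elsewhere $\rho$ is locally constant. Thus the density is exactly transported.

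The boundary conditions hold because $\tilde\psi$ vanishes on the lids, while near them $\tilde\psi$ is affine in $z$ and $\tilde v$ is independent of $z$. The fluid is at rest for $t\le t_N$.

Define $F$ by (2.1). It is flat on $\mathcal B_{N+2}$, and all its derivatives are bounded elsewhere. Hence $F\in C^\infty([0,T]\times\overline\Omega)$, and $F=0$ for $t\le t_N$.

*Property (a).* Regularity gives the smooth extension away from $x=0$. On $\mathcal B_{N+2}$ we have $u-S^\natural\in\mathcal U^0$, $\ u_x-e_0\in\mathcal A^1$ and $v\in\mathcal U^1$. Since $e_0$ is bounded, Lemma 4 shows that $\mathbf v$, $\nabla\mathbf v$ and $w$ are bounded.

*Property (c).* In layer 1,
$$\partial_z\rho=\frac{a_1\Phi_1'(r)}{\partial_rZ_1^*},\qquad \partial_x\rho=-\frac{a_1\Phi_1'(r)\,\partial_xZ_1^*}{\partial_rZ_1^*}.$$
For $|x|\le\Gamma(t)$, (5.8) and Proposition 3 give
$$0<\partial_rZ_1^*\le\Gamma^{1/2-o(1)},\qquad \partial_xZ_1^*\ge\Gamma^{-1+o(1)}.$$
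Using $dz=\partial_rZ_1^*\,dr$, we obtain
$$\|\partial_z\rho\|_{L^\infty}\ge\Gamma^{-\frac12+o(1)},\qquad \|\partial_x\rho\|_{L^q}^q\ge\Gamma^{-\frac32(q-1)+o(1)}.$$

For $|x|\le\Gamma(t)$, $z'\in(0,h)$ and $|z-z_*|<h$,
$$|p_x(t,x,z)-p_x(t,x,z')|=a_1\int|\Phi_1'(r)|\,\partial_xZ_1^*\,dr\ge\Gamma^{-1+o(1)}.$$
Since $u_{xx}-p_x=\mathcal N_1-F_1\in\mathcal A^0$, it follows that $\|u_{xx}\|_{L^2}^2\ge\Gamma^{-1+o(1)}$. The definition of $\Gamma$ now gives the stated rates.

Finally, at each small $x\neq0$ the limit $\rho(T,x,\cdot)$ changes by $a_1$ across a vertical distance $\preceq|x|^{1/2}$. So it has no continuous extension to $x=0$.

*Uniqueness.* Let $(\delta\mathbf v,\delta\rho)$ be the difference of two smooth solutions on $[0,T']$, with $T'<T$. Test the difference equations with $\delta\mathbf v$ and $\delta\rho$. The pressure contributes $\int\delta\rho\,\delta w$. Every term containing $\delta w$ is linear in it, and $\|\delta w\|_{L^2}\le C\|\nabla_h\delta\mathbf v\|_{L^2}$. Young's inequality and the horizontal viscosity absorb these terms. Gronwall's inequality for $\int\big(m(\rho)|\delta\mathbf v|^2+|\delta\rho|^2\big)$ shows that the solutions coincide. ∎

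### Proof of Theorem 2

After normalization $m$ is a positive constant, and $v=0$. Cut off the local solution of Section 5 by taking stream function $\chi_N\psi$ and
$$\rho^\flat=\rho_0+\chi_N(\rho-\rho_0),\qquad p^\flat=\chi_NP-\int_0^z\rho^\flat .$$
The resulting force $F_1$ is smooth up to $t=T$, vanishes off $\mathcal B_N$, and is flat on $\mathcal B_{N+1}$. It is independent of $z$ near the lids. Moreover $\int_0^1\langle F_1\rangle\,dz=0$, because $\int_0^1u\,dz=0$.

Let $U(t,z)$ solve
$$mU_t-\nu U_{zz}=-\langle F_1\rangle,\qquad U|_{t=0}=0,\qquad U_z|_{z=0,1}=0 .$$
By even reflection, $U$ is smooth up to $t=T$. It has vertical mean zero.

Choose $b_*\in C^\infty(\mathbb T)$ with $\langle b_*\rangle=1$, supported away from $[-R_N,R_N]$. Add the velocity field $\big(b_*U,\,-b_*'\int_0^zU\big)$. Its support is disjoint from that of the previous velocity, and its nonlinear terms have horizontal mean zero. So the new force satisfies $\langle F_1\rangle=0$.

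The function $\Theta=\int_0^xF_1\,dx'$ is therefore periodic. It is smooth up to $t=T$ and flat on $\mathcal B_{N+1}$. Take pressure $p^\flat-\Theta$ and density $\rho^\flat+\Theta_z$. Then hydrostatic balance holds, and the momentum equation holds with $F=0$.

Define $Q=D(\rho^\flat+\Theta_z)$. It is regular. On $\mathcal B_{N+1}$ it equals $D\Theta_z$, which is flat. Hence $Q\in C^\infty([0,T]\times\overline\Omega)$.

Near the singular set the velocity is unchanged, and the density has changed by a smooth function. So (a) and (c) hold, and uniqueness follows as before. ∎
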